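\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,mathrsfs,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bet}{\beta_{1}^{(2)}}

\begin{document}

\title{Strong $1$-Boundedness of Groups with $\beta_{1}^{(2)}=0$ Needs Short Relations, but not Soficity.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the von Neumann algebra of an infinite finitely presented group with $\bet=0$ is strongly $1$-bounded, with no soficity assumption. This follows from an estimate on microstate spaces in which B\'ezout's theorem replaces the determinant hypothesis of Jung and Shlyakhtenko. The estimate applies to all finitely generated groups and is attained up to a constant factor. Finite generation alone does not give strong $1$-boundedness: we construct a finitely generated sofic group $\Gamma$ with $\bet(\Gamma)=0$ and $L(\Gamma)\cong L(\mathbb{F}_{2})$.
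\end{abstract}

\maketitle

\section{Introduction.}

Voiculescu's free entropy dimension $\delta_{0}(X)$ \cite{V3} measures the size of the spaces of matricial microstates of a self-adjoint tuple $X$ in a tracial von Neumann algebra. If $\K_{\epsilon}(X)$ denotes the exponential growth rate of their $\epsilon$-covering numbers, then $\delta_{0}(X)$ is the upper limit of $\K_{\epsilon}(X)/|\log\epsilon|$ as $\epsilon\to0$. Jung \cite{J1} calls $X$ \emph{$r$-bounded} if
\[
\K_{\epsilon}(X)\leq r|\log\epsilon|+\textrm{const}
\]
for small $\epsilon$. As in \cite{S}, a von Neumann algebra is \emph{strongly $1$-bounded} if it is generated by a $1$-bounded tuple $X$ and one of the following holds: some entry of $X$ has finite free entropy, the algebra is amenable, or $X$ is a non-amenability set. By results of Jung \cite{J1} and Hayes \cite[Proposition A.16]{H}, every finite generating tuple of such an algebra is $1$-bounded. Hence $L(\mathbb{F}_{2})$ is not strongly $1$-bounded.

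Shlyakhtenko \cite{S}, following Jung \cite{J2}, proved that $L(\Gamma)$ is strongly $1$-bounded when $\Gamma$ is infinite, finitely presented and sofic with $\bet(\Gamma)=0$. Hayes, Jekel and Kunnawalkam Elayavalli gave another proof in \cite{HJK1}. These arguments need the Jacobian of the relations to have positive Fuglede--Kadison determinant, and soficity is there to supply this; see \cite{CSH} for an extension of that method. The determinant condition has been avoided for property (T) groups \cite{HJK2} and for finitely presented i.c.c.\ inner amenable groups \cite{HK}. It cannot be obtained from the determinant conjecture for all groups, to which a counterexample has been announced \cite{O2}.

In this paper we decide whether each of the two hypotheses, soficity and finite presentation, can be dropped.

Soficity can. Let $\Gamma$ be infinite and finitely generated, and let $1+b(s)$ be the dimension of the space of $\ell^{2}(\Gamma)$-valued cocycles which are only required to respect the relators of length at most $s$. Then $b(s)$ decreases to $\bet(\Gamma)$. Our main theorem (Theorem \ref{thm:groups}) says that the real and imaginary parts $X$ of the generators satisfy
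\begin{equation}\label{eq:intro}
\K_{\epsilon}(X)\leq|\log\epsilon|+\int_{1}^{1/\epsilon}b(s)\frac{ds}{s}+\textrm{const}.
\end{equation}
So $L(\Gamma)$ is strongly $1$-bounded as soon as $\int_{1}^{\infty}b(s)\,ds/s<\infty$, and in particular for \emph{every} infinite finitely presented group with $\bet(\Gamma)=0$. (If there are no microstates this is vacuous; the point is that when there are, no determinant bound is needed.) Inequality (\ref{eq:intro}) is a case of an estimate for arbitrary tuples, which removes the determinant hypothesis from Jung's rank theorem altogether.

Finite presentation cannot be dropped. We construct a sofic group $\Gamma$ on seven generators with $\bet(\Gamma)=0$ and $L(\Gamma)\cong L(\mathbb{F}_{2})$ (Theorem \ref{thm:free}). Thus the vanishing of $\bet$ is not an invariant of the group von Neumann algebra, which answers a question recorded as open in \cite[\S1]{S3}. A variant of the construction shows that the integral in (\ref{eq:intro}) can give the true order of $\K_{\epsilon}(X)-|\log\epsilon|$ (Theorem \ref{thm:sharp}).

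To prove the estimate, we move an exponentially large fraction of any separated set of microstates onto one algebraic variety of nearly the expected dimension. Small singular values of the Jacobian determine how good the microstates must be for this to work. They do not affect the degree of the variety, and so they do not appear in the final bound. Bounding covering numbers by degrees is a classical idea, see \cite{YC,Lo}. The counterexample relies on the trace-preserving flows from OpenAI's proof that the free group factors are isomorphic \cite{O1}, and on a Baire category argument of Shlyakhtenko \cite{S2,S3}. We adapt both to amalgams over finite groups, with full proofs. What we add is a way to absorb a generator using others which commute with larger finite subgroups, so that infinitely many absorptions drive $\bet$ to zero.

\section{Estimates on Covering Numbers.}

\subsection{Preliminaries and notation.}

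Let $X=(X_{1},\dots,X_{n})$ be a self-adjoint tuple generating $(M,\tau)$. Write $\mathcal{E}_{N}$ for the Euclidean space of $n$-tuples of self-adjoint $N\times N$ matrices with norm $\Vert Y\Vert_{2}^{2}=\sum_{j}N^{-1}\operatorname{Tr}Y_{j}^{2}$. It has dimension $nN^{2}$. We put $\Vert Y\Vert_{\infty}=\max_{j}\Vert Y_{j}\Vert$. Let $\Omega_{R}(l,\eta,N)$ be the set of $Y\in\mathcal{E}_{N}$ with $\Vert Y\Vert_{\infty}\leq R$ whose moments of degree at most $l$ are within $\eta$ of those of $X$. If $K_{\epsilon}(\Omega)$ is the least number of open $\epsilon$-balls covering $\Omega$, then
\[
\K_{\epsilon}(X)=\sup_{R}\inf_{l,\eta}\limsup_{N\to\infty}N^{-2}\log K_{\epsilon}(\Omega_{R}(l,\eta,N)).
\]
By \cite[Corollary 1.4]{J1}, defining $r$-boundedness through $\K_{\epsilon}$ is equivalent to defining it through free entropy, as is done in \cite{S}. With $R$ fixed, a statement holds for \emph{good microstates} if it holds on $\Omega_{R}(l,\eta,N)$ for some $l,\eta$ and all large $N$. A set is \emph{$\epsilon$-separated} if its points are at mutual distance at least $\epsilon$.

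For a tuple $F$ of non-commutative polynomials, $\partial F(X)$ is the matrix of its free difference quotients, with entries in $M\bar{\otimes}M^{o}$. Ranks and dimensions are taken over this algebra. For $s\geq1$, the polynomials of degree at most $s$ that vanish at $X$ form a finite-dimensional $*$-closed space. Let $F_{s}$ be a basis of it consisting of self-adjoint polynomials, and put
\[
r(s)=\operatorname{rank}\partial F_{s}(X),\qquad d_{X}(s)=n-r(s)=\dim\ker\partial F_{s}(X).
\]
The function $r$ is nondecreasing and jumps only at integers. We set $r(s)=0$ for $s<1$.

We view $F_{s}$ as a real polynomial map on $\mathcal{E}_{N}$. The complexification of its differential $DF_{s}(Y)$ is $\partial F_{s}(Y)$, acting by left and right multiplications. The numbers $N^{-2}\operatorname{Tr}\big((DF_{s}(Y)^{*}DF_{s}(Y))^{p}\big)$ are therefore polynomials in the moments of $Y$. They converge to the moments of $\partial F_{s}(X)^{*}\partial F_{s}(X)$ as $l\to\infty$ and $\eta\to0$. Hence for every $\theta>0$ there is $\sigma>0$ such that, for good microstates $Y$,
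\begin{equation}\label{eq:sing}
DF_{s}(Y)\text{ has at least }(r(s)-\theta)N^{2}\text{ singular values }\geq\sigma.
\end{equation}
Expanding monomials also gives a constant $C$, independent of $N$, with
\begin{equation}\label{eq:lip}
\Vert DF_{s}(Y)\Vert\leq C,\qquad\Vert DF_{s}(Y+H)-DF_{s}(Y)\Vert\leq C\Vert H\Vert_{\infty}
\end{equation}
whenever $\Vert Y\Vert_{\infty}\leq R$ and $\Vert H\Vert_{\infty}\leq1$. The norms on the left are operator norms between Euclidean spaces.

\subsection{Three finite-dimensional lemmas.}

\begin{lem}\label{lem:bezout}
Let $0\leq m\leq D$, and let $G:\mathbb{R}^{D}\to\mathbb{R}^{m}$ be a polynomial map whose components have degrees at most $\delta_{1},\dots,\delta_{m}$, where $\delta_{i}\geq1$. For almost every $y\in\mathbb{R}^{m}$ and all $0<\epsilon\leq\rho$, an $\epsilon$-separated subset of $\{x:G(x)=y,\ |x|\leq\rho\}$ has at most $2^{D}(8\rho/\epsilon)^{D-m}\delta_{1}\cdots\delta_{m}$ points.
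\end{lem}

\begin{proof}
The critical values of $G:\mathbb{C}^{D}\to\mathbb{C}^{m}$ lie in a proper algebraic subset, which meets $\mathbb{R}^{m}$ in a null set. For any other $y$, the set $Z=\{z\in\mathbb{C}^{D}:G(z)=y\}$ is empty or a closed complex submanifold of dimension $k=D-m$. Put $\Delta=\prod\delta_{i}$. If $k=0$, then $|Z|\leq\Delta$ by B\'ezout's theorem, so let $k\geq1$. Write $\omega_{k}$ for the volume of the unit ball of $\mathbb{R}^{k}$.

The open complex balls of radius $\epsilon/2$ about the given points are disjoint. They lie in
\[
T=\{z:|\operatorname{Re}z|\leq2\rho,\ |\operatorname{Im}z|\leq\epsilon/2\}.
\]
By Lelong's inequality \cite{Ch}, $Z$ has volume at least $\omega_{2k}(\epsilon/2)^{2k}$ in each of them.

By Wirtinger's formula \cite{Ch}, the volume of $Z\cap T$ is the sum of the volumes, counted with multiplicity, of its projections to the $\binom{D}{k}$ coordinate subspaces $\mathbb{C}^{k}$. A point at which such a projection is a local isomorphism is a nondegenerate solution of $G=y$ together with $k$ linear equations. So the multiplicity is at most $\Delta$ almost everywhere, by B\'ezout's theorem. Each projection of $T$ has volume $\omega_{k}^{2}(\rho\epsilon)^{k}$. The number of points is thus at most $2^{D}\Delta(\omega_{k}^{2}/\omega_{2k})(4\rho/\epsilon)^{k}$. Finally $\omega_{k}^{2}\leq2^{k}\omega_{2k}$, since the unit ball of $\mathbb{R}^{2k}$ contains a product of two balls of radius $2^{-1/2}$.
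\end{proof}

\begin{lem}\label{lem:local}
Given $a\geq1$ and $\theta>0$, there is $t_{0}>0$ such that the following holds for all large $N$, all $m\geq\theta N^{2}$ and all $0<t\leq t_{0}$. Let $G:\mathcal{E}_{N}\to\mathbb{R}^{m}$ be polynomial and $Y\in\mathcal{E}_{N}$. Suppose that $|G(Y)|\leq t/2$, that $DG(Y)$ has a right inverse $T$ with $\Vert T\Vert\leq a$, and that
\[
\Vert DG(Y+H)-DG(Y)\Vert\leq a\Vert H\Vert_{\infty}\qquad\text{for }\Vert H\Vert_{\infty}\leq1.
\]
Then the image under $G$ of $\{Y':\Vert Y'-Y\Vert_{2}\leq at\}$ covers at least the fraction $2^{-2m-1}$ of the volume of the ball $B(0,2t)\subset\mathbb{R}^{m}$.
\end{lem}

\begin{proof}
Put $\kappa=(40/\theta)^{1/2}$ and $t_{0}=1/(2\kappa a^{3})$. Let $z$ be uniform in the unit ball of $\mathbb{R}^{m}$. Recall that $\Pr(|\langle z,u\rangle|>s)\leq2e^{-ms^{2}/2}$ for a unit vector $u$. For a unit vector $v\in\mathbb{C}^{N}$, the functional $z\mapsto\langle(Tz)_{j}v,v\rangle$ has norm at most $a\sqrt{N}$. It therefore exceeds $\kappa a/2$ in absolute value with probability at most $2e^{-5N}$. The norm of a self-adjoint matrix is at most twice the maximum of the absolute value of its quadratic form on a $\frac{1}{4}$-net of the sphere, and there is such a net with at most $81^{N}$ points. Since $81<e^{5}$, for large $N$ the convex set
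\[
Q=\{z:|z|\leq t,\ \Vert Tz\Vert_{\infty}\leq\kappa at\}
\]
has at least half the volume of $B(0,t)$.

On $Q$, the map $\Phi(z)=G(Y+Tz)$ satisfies $\Vert D\Phi-1\Vert\leq\kappa a^{3}t\leq1/2$. So $\Phi$ is injective on $Q$, its Jacobian is at least $2^{-m}$, and $|\Phi(z)|\leq t/2+3t/2$. The volume of $\Phi(Q)\subset B(0,2t)$ is thus at least $2^{-m-1}$ times that of $B(0,t)$.
\end{proof}

The relations are usually redundant. The next lemma extracts an independent system from them without mixing different degrees.

\begin{lem}\label{lem:random}
Fix $0<r_{1}<\dots<r_{J}\leq n$, $0<\theta<r_{1}/4$, $\sigma,C>0$ and integers $k_{j}$. Put $s_{0}=0$, $s_{j}=\lfloor(r_{j}-2\theta)N^{2}\rfloor$ and $m_{j}=s_{j}-s_{j-1}$. Let $P_{j}:\mathbb{R}^{k_{j}N^{2}}\to\mathbb{R}^{m_{j}}$ be independent random matrices with independent centered Gaussian entries of variance $N^{-2}$. There is a constant $a$, independent of $N$, with the following property for large $N$.

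Suppose that $B_{j}:\mathcal{E}_{N}\to\mathbb{R}^{k_{j}N^{2}}$ has norm at most $C$ and at least $(r_{j}-\theta)N^{2}$ singular values $\geq\sigma$, for each $j$. Then with probability at least $1/2$, all $\Vert P_{j}\Vert\leq a$ and $(P_{j}B_{j})_{j\leq J}:\mathcal{E}_{N}\to\mathbb{R}^{s_{J}}$ has a right inverse of norm at most $a$.
\end{lem}

\begin{proof}
The singular values of an $m\times d$ standard Gaussian matrix with $m\leq d$ lie within $\sqrt{m}+u$ of $\sqrt{d}$, with probability at least $1-2e^{-u^{2}/2}$ \cite[Theorem II.13]{DS}. This bounds $\Vert P_{j}\Vert$ with probability tending to $1$.

Suppose that $A=(P_{i}B_{i})_{i<j}$ has a right inverse $T$, and condition on $P_{1},\dots,P_{j-1}$. The kernel of $A$ has codimension $s_{j-1}$. So it contains a subspace $W$ of dimension at least $m_{j}+\theta N^{2}$ on which $\Vert B_{j}v\Vert\geq\sigma\Vert v\Vert$. The restriction of $P_{j}$ to $B_{j}W$ is again Gaussian, and
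\[
\sqrt{\dim W}-\sqrt{m_{j}}\geq\theta N/(2\sqrt{n}).
\]
With probability tending to $1$, its singular values are therefore at least $\theta/(4\sqrt{n})$. In that case $P_{j}B_{j}$ has a right inverse $U$ with values in $W$ and norm at most $4\sqrt{n}/(\theta\sigma)$. Then $(u,v)\mapsto Tu+U(v-P_{j}B_{j}Tu)$ is a right inverse of $(A,P_{j}B_{j})$. Induction on $j$ finishes the proof.
\end{proof}

\subsection{The main estimate and $r$-boundedness.}

\begin{thm}\label{thm:main}
For every self-adjoint $n$-tuple $X$ and every $0<\epsilon<1$,
\[
\K_{\epsilon}(X)\leq n\log\big(128(1+\Vert X\Vert_{2})\big)+\int_{1}^{1/\epsilon}d_{X}(s)\frac{ds}{s}.
\]
\end{thm}

\begin{proof}
Fix $R$ and $\epsilon$, and put $D=nN^{2}$ and $\rho=1+\Vert X\Vert_{2}$. Let $L_{1}<\dots<L_{J}$ be the integers in $[1,1/\epsilon]$ at which $r$ jumps, and let $r_{j}=r(L_{j})$, $r_{0}=0$. If there are none, the claim follows from Lemma \ref{lem:bezout} with $m=0$. Otherwise fix $0<\theta<r_{1}/4$, and choose $\sigma$ and $C$ so that (\ref{eq:sing}) and (\ref{eq:lip}) hold for each $F_{L_{j}}$. Let $m_{j}$ be as in Lemma \ref{lem:random}, and let $m=\sum m_{j}$, so that $m\geq\theta N^{2}$ for large $N$.

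Let $\Sigma$ be a maximal $\epsilon$-separated subset of $\Omega_{R}(l,\eta,N)$. Its cardinality bounds the covering number. Apply Lemma \ref{lem:random} to $B_{j}=DF_{L_{j}}(Y)$ for each $Y\in\Sigma$. By averaging, one choice of $P_{1},\dots,P_{J}$ works for all $Y$ in a subset $\Sigma'$ with $|\Sigma'|\geq|\Sigma|/2$. Put
\[
G=(P_{j}F_{L_{j}})_{j\leq J}:\mathcal{E}_{N}\to\mathbb{R}^{m}.
\]
This map has $m_{j}$ components of degree at most $L_{j}$. It satisfies the two conditions on $DG$ in Lemma \ref{lem:local} at every $Y\in\Sigma'$, with a constant $a$ that does not depend on $l$, $\eta$ or $N$. Fix $t\leq t_{0}$ with $at\leq\epsilon/4$. Only now do we make the final choice of $l$ and $\eta$. Since $F_{L_{j}}(X)=0$, we can choose them so that $|G(Y)|\leq t/2$ and $\Vert Y\Vert_{2}\leq\rho-1/2$ on $\Sigma'$.

By Lemma \ref{lem:local} and averaging over $B(0,2t)$, there is a set of $y$ of positive measure for which $G^{-1}(y)$ comes within $\epsilon/4$ of at least $2^{-2m-1}|\Sigma'|$ points of $\Sigma'$. For such $y$, the fiber contains an $\epsilon/2$-separated set of that size in the ball of radius $\rho$. Lemma \ref{lem:bezout} gives
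\[
|\Sigma|\leq2^{2m+2}\,2^{D}(16\rho/\epsilon)^{D-m}\prod_{j}L_{j}^{m_{j}}\leq4(128\rho)^{D}\epsilon^{-(D-m)}\prod_{j}L_{j}^{m_{j}}.
\]
The constants $\sigma$, $a$ and $t$ have disappeared. Take logarithms, divide by $N^{2}$, and let $N\to\infty$ and then $\theta\to0$. The resulting bound does not depend on $R$, so
\[
\K_{\epsilon}(X)\leq n\log(128\rho)+(n-r_{J})|\log\epsilon|+\sum_{j}(r_{j}-r_{j-1})\log L_{j}.
\]
For $1\leq s\leq1/\epsilon$ we have $d_{X}(s)=n-r_{J}+\sum_{L_{j}>s}(r_{j}-r_{j-1})$. So the last two terms add up to the integral in the statement.
\end{proof}

The following was proved in \cite[Theorem 6.9]{J2} and \cite[Theorem 2.5]{S} under the additional assumption that $\partial F(X)$ has positive Fuglede--Kadison determinant.

\begin{cor}
If $F$ is a finite tuple of polynomials with $F(X)=0$, then $X$ is $(n-\operatorname{rank}\partial F(X))$-bounded.
\end{cor}

\begin{proof}
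For $s\geq\deg F$ we have $d_{X}(s)\leq n-\operatorname{rank}\partial F(X)$.
\end{proof}

\section{Applications.}

Let $\Gamma$ be an infinite group with a finite generating set $S$. A \emph{relator} is any word in $S^{\pm1}$ that is trivial in $\Gamma$. Let $Z_{s}\subset\ell^{2}(\Gamma)^{S}$ be the space of cocycles $c:\mathbb{F}(S)\to\ell^{2}(\Gamma)$ that vanish on all relators of length at most $s$. It is the kernel of the matrix of Fox derivatives of these relators. Put
\[
b(s)=\dim_{L(\Gamma)}Z_{s}-1.
\]
The spaces $Z_{s}$ decrease to $Z^{1}(\Gamma,\ell^{2}(\Gamma))$, which has dimension $\bet(\Gamma)+1$ (see \cite{Lu}). So $b(s)$ decreases to $\bet(\Gamma)$. Let $X$ be the tuple of real and imaginary parts of the elements of $S$ in $M=L(\Gamma)$.

\begin{lem}\label{lem:fox}
For $s\geq2$ we have $d_{X}(s)\leq1+b(s)$.
\end{lem}

\begin{proof}
An element of $\ker\partial F_{s}(X)$ is the same thing as a derivation $\delta$ from the polynomial algebra to $L^{2}(M\bar{\otimes}M^{o})$ that kills $F_{s}$. For $g\in S$, let $u_{g}$ be the polynomial of degree one with $u_{g}(X)=g$, and put $u_{g^{-1}}=u_{g}^{*}$. Extend this multiplicatively to words $w$, and let $c(w)=\delta(u_{w})w^{-1}$.

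Since $\delta$ kills $u_{g}u_{g}^{*}-1$ and $u_{g}^{*}u_{g}-1$, the map $c$ is a cocycle on $\mathbb{F}(S)$ for the action of $g$ by $g\otimes(g^{-1})^{o}$, and $(c(g))_{g\in S}$ determines $\delta$. The cocycle vanishes on relators of length at most $s$. So $\ker\partial F_{s}(X)$ embeds, as a module, in the kernel of the image of the Fox matrix under $g\mapsto g\otimes(g^{-1})^{o}$. This map is a trace-preserving embedding of $L(\Gamma)$, so the latter kernel has dimension $1+b(s)$.
\end{proof}

\begin{thm}\label{thm:groups}
Let $\Gamma$ be an infinite finitely generated group. Then (\ref{eq:intro}) holds for $0<\epsilon<1$, with a constant depending only on $|S|$. If $\int_{1}^{\infty}b(s)\,ds/s<\infty$, then $L(\Gamma)$ is strongly $1$-bounded.

In particular, let $\Gamma$ be infinite and finitely presented. Then $X$ is $(\bet(\Gamma)+1)$-bounded, and if $\bet(\Gamma)=0$ then $L(\Gamma)$ is strongly $1$-bounded.
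\end{thm}

\begin{proof}
Theorem \ref{thm:main} and Lemma \ref{lem:fox} give (\ref{eq:intro}). If the integral converges, $X$ is $1$-bounded. Either $\Gamma$ is amenable, and then so is $L(\Gamma)$, or $X$ is a non-amenability set \cite{H}. In both cases $L(\Gamma)$ is strongly $1$-bounded. For a finitely presented group, $b(s)=\bet(\Gamma)$ for large $s$.
\end{proof}

\begin{cor}
Let $\Gamma$ be infinite and finitely generated with $\bet(\Gamma)=0$. Then $L(\Gamma)$ is strongly $1$-bounded in each of the following cases:\\
(a) $\Gamma$ is of type $FP_{2}$ over $\mathbb{Q}$;\\
(b) $\Gamma$ satisfies the strong Atiyah conjecture over $\mathbb{Q}$ and its finite subgroups have bounded order.
\end{cor}

\begin{proof}
In case (a), the Fox derivatives of finitely many relators generate those of all relators over $\mathbb{Q}\Gamma$. In case (b), $b$ takes values in a discrete set. Either way $b(s)=0$ for large $s$.
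\end{proof}

\section{Finitely Generated Counterexamples.}

\subsection{The groups.}

Let $\Lambda=(\mathbb{Z}/2)\wr\mathbb{Z}$. It is generated by commuting involutions $a_{i}$, $i\in\mathbb{Z}$, and an element $t$ with $ta_{i}t^{-1}=a_{i+1}$. For $j\geq1$ put $k(j)=\lceil j/2\rceil+1$ and $A_{j}=\langle a_{1},\dots,a_{k(j)}\rangle$. Note that $\sum_{j}|A_{j}|^{-1}=1$. Define
\[
G_{j}=\langle\Lambda,\ x_{i}\ (i\geq j)\mid x_{i}\text{ commutes with }A_{i}\rangle.
\]
We call the $x_{i}$ \emph{letters}. The group $G_{j}$ is the semidirect product of $\Lambda$ with the free group on the elements $\lambda x_{i}\lambda^{-1}$, where $i\geq j$ and $\lambda\in\Lambda/A_{i}$. Also $G_{j}=G_{j+1}*_{A_{j}}(A_{j}\times\langle x_{j}\rangle)$.

Fix $j$ and an integer $m\geq32$, and write $k=k(j)$, so that $k(j+4)=k+2$. Put
\[
y_{i}=x_{j+i}\ (i=1,2,3),\qquad z=t^{-2}x_{j+4}t^{2},\qquad z'=a_{k+3}za_{k+3},\qquad v_{p}=z^{p}z'z^{-p}.
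\]
All these elements commute with $A_{j}$. Let $[p]\in\{1,2,3\}$ be the residue of $p$ modulo $3$, and define
\[
w_{j}=\prod_{p=1}^{3m}v_{p}\,y_{[p]}\,v_{p}^{-1}.
\]
Since $w_{j}x_{j+5}$ commutes with $A_{j}$, there is a retraction $\rho_{j}:G_{j}\to G_{j+1}$ with $\rho_{j}(x_{j})=w_{j}x_{j+5}$.

Now choose an integer $m=m_{j}\geq32$ for each $j$. Let $\pi_{j}=\rho_{j-1}\cdots\rho_{1}:G_{1}\to G_{j}$, and let
\[
\Gamma=\varinjlim(G_{j},\rho_{j})=G_{1}\big/\langle\!\langle x_{j}^{-1}w_{j}x_{j+5}:j\geq1\rangle\!\rangle.
\]
The word $w_{j}$ involves only $\Lambda$ and $x_{j+1},\dots,x_{j+4}$. So the recursion $x_{j+5}=w_{j}^{-1}x_{j}$ shows that $\Gamma$ is generated by $S=\{a_{0},t,x_{1},\dots,x_{5}\}$.

Let $|w_{j}|$ be the length of $w_{j}$ as a word in $a_{0}$, $t$ and the letters, and put $\lambda_{j}=\prod_{i<j}(1+|w_{i}|)$. By induction, the recursion expresses each $x_{i}$ with $i\leq j+4$ as a word of length at most $\lambda_{j}$ in $S$. Likewise each element of $\pi_{j}(S)$ is a word of length at most $\lambda_{j}$ in $a_{0}$, $t$ and the letters of $G_{j}$.

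\begin{lem}\label{lem:betti}
For every choice of $(m_{j})$, the group $\Gamma$ is infinite and sofic. There is an absolute constant $C$ such that $b(s)\leq7/|A_{j}|$ for $s\geq C(\lambda_{j}+j)$. In particular $\bet(\Gamma)=0$.
\end{lem}

\begin{proof}
Killing all letters retracts $\Gamma$ onto $\Lambda$, so $\Gamma$ contains $\Lambda$. Each $G_{j}$ is free-by-amenable, hence sofic, and direct limits of sofic groups are sofic \cite{ES}.

Regard $a_{i}=t^{i}a_{0}t^{-i}$ and the $x_{i}$ as words in $S$. Then $a_{i+1}t=ta_{i}$ and $x_{i}=w_{i}x_{i+5}$ hold already in $\mathbb{F}(S)$. Let $k=k(j)$. For $s\geq C(\lambda_{j}+j)$, every $c\in Z_{s}$ respects the defining relations of $A_{j}$, as well as the relations saying that $x_{j},\dots,x_{j+4}$ commute with $A_{j}$.

The restriction of $c$ to the finite group $A_{j}$ is inner, so it lies in a module of dimension at most $1$. Suppose it is zero. Then $c(t)$ is fixed by $a_{2},\dots,a_{k}$, and $c(x_{j}),\dots,c(x_{j+4})$ are fixed by $A_{j}$. These six vectors lie in modules of total dimension $(2+5)/|A_{j}|$. If they vanish too, then $c(a_{0})=0$, and $c(x_{i})=0$ for $i<j$ by downward induction. So $c=0$. Therefore $\dim Z_{s}\leq1+7/|A_{j}|$.
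\end{proof}

Free group factors were realized by similar amalgams in \cite{PS}.

\begin{lem}\label{lem:LG}
$L(G_{1})\cong L(\mathbb{F}_{2})$.
\end{lem}

\begin{proof}
Since $\Lambda$ is amenable and i.c.c., $\mathcal{R}=L(\Lambda)$ is the hyperfinite II$_{1}$ factor. Let $p_{j,\chi}$ be the minimal projections of $\mathbb{C}A_{j}$. Let $(S_{j,\chi})$ be a free semicircular family, free from $\mathcal{R}$, and put $Y_{j}=|A_{j}|^{1/2}\sum_{\chi}p_{j,\chi}S_{j,\chi}p_{j,\chi}$. By Dykema's description of the free group factors \cite[\S2]{D}, $\mathcal{R}$ and the $Y_{j}$ generate $L(\mathbb{F}_{r})$ with $r=1+\sum_{j,\chi}\tau(p_{j,\chi})^{2}=2$.

The $Y_{j}$ form an $\mathcal{R}$-valued semicircular family. For $g\in\Lambda$, the covariance $E_{\mathcal{R}}(Y_{i}gY_{j})$ is $g$ if $i=j$ and $g\in A_{j}$, and is $0$ otherwise. So for $g_{0},\dots,g_{q}\in\Lambda$, the trace $\tau(g_{0}Y_{j_{1}}g_{1}\cdots Y_{j_{q}}g_{q})$ vanishes unless $g_{0}\cdots g_{q}=e$. In that case it counts the non-crossing pairings in which every pair $u<v$ has $j_{u}=j_{v}$ and $g_{u}\cdots g_{v-1}\in A_{j_{u}}$.

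Let $Y_{j}'$ be a standard semicircular generator of $W^{*}(x_{j})\subset L(G_{1})$. The elements $gY_{j}'g^{-1}$, for $j\geq1$ and $g\in\Lambda/A_{j}$, form a free semicircular family. Hence the same formula holds with $Y_{j}'$ in place of $Y_{j}$, and the two algebras are isomorphic.
\end{proof}

\subsection{Absorbing one letter.}

In this subsection $j$ is fixed, and we write $P=G_{j+1}$, $A=A_{j}$ and $M=L(G_{j})$. Let $\mathbb{R}[P/A]$ be the space of finitely supported real functions on $P/A$, with the $\ell^{2}$ norm, and let $\delta_{A}$ be the indicator of the trivial coset. Call a cocycle $c:P\to\mathbb{R}[P/A]$ \emph{admissible} if it vanishes on $\Lambda$ and on all letters other than $y_{1},y_{2},y_{3}$. By the presentation of $P$, the values $h_{i}=c(y_{i})$ can be arbitrary $A_{j+i}$-invariant vectors. Let $\mathscr{G}$ be the group of trace-preserving automorphisms of $M$ that fix $\Lambda$ and all $x_{i}$ with $i\geq j+4$.

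The next lemma and its proof are a version with amalgamation of the flow construction in \cite[\S3]{O1}, which goes back to Voiculescu \cite{Vc}.

\begin{lem}\label{lem:flow}
Suppose that $G_{j}=P*_{A}(A\times\langle x\rangle)$ for an element $x$ of infinite order, and let $c$ be admissible. Then there is $\sigma\in\mathscr{G}$ such that, for all $g\in P$,
\[
\Vert\sigma(g)-g\Vert_{2}\leq2\Vert c(g)\Vert,\qquad\Vert\sigma(g)-xg\Vert_{2}\leq2\Vert c(g)-\delta_{A}\Vert.
\]
\end{lem}

\begin{proof}
Write $x=e^{i\Theta}$, where $\Theta\in W^{*}(x)$ is uniformly distributed on $[-\pi,\pi]$. For $v=gA$ put $\Theta_{v}=g\Theta g^{-1}$. These elements are free and centered. So $\Theta(h)=\sum_{v}h(v)\Theta_{v}$ satisfies $\Vert\Theta(h)\Vert_{2}=(\pi/\sqrt{3})\Vert h\Vert\leq2\Vert h\Vert$.

Let $\mathscr{B}$ be the algebraic free product of copies $\mathscr{C}_{v}$ of $C^{*}(\Theta)$, $v\in P/A$, and let $\mathscr{A}=\mathscr{B}\rtimes P$ be the algebraic crossed product. Let $\mathscr{U}$ be the Banach Lie group of triples $U=(U_{1},U_{2},U_{3})$ of unitaries in $M$ such that $U_{i}$ commutes with $A_{j+i}$. Each $U\in\mathscr{U}$ defines a $*$-homomorphism $\operatorname{ev}_{U}:\mathscr{A}\to M$. It sends $y_{i}$ to $U_{i}$, and is the identity on $\Lambda$, on the other letters of $P$, and on $\mathscr{C}_{A}=C^{*}(\Theta)$.

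The element $\operatorname{ev}_{U}\Theta(h_{i})$ is self-adjoint and commutes with $A_{j+i}$. Hence
\[
U_{i}'=\sqrt{-1}\,\operatorname{ev}_{U}(\Theta(h_{i}))\,U_{i}
\]
is a bounded, Lipschitz, real-analytic vector field on $\mathscr{U}$. Let $U(s)$, $s\in\mathbb{R}$, be its trajectory starting at $(y_{1},y_{2},y_{3})$. It is real-analytic in $s$. Put $\operatorname{ev}_{s}=\operatorname{ev}_{U(s)}$.

Since $c$ is a cocycle vanishing on $A$, there is a derivation $\delta$ of $\mathscr{A}$ with $\delta(\mathscr{C}_{A})=0$ and $\delta(g)=i\Theta(c(g))g$ for $g\in P$. Checking on generators gives $\frac{d}{ds}\operatorname{ev}_{s}=\operatorname{ev}_{s}\circ\delta$.

We claim that $\tau\circ\operatorname{ev}_{0}\circ\delta=0$. The derivation preserves each space $\mathscr{B}g$, and $\tau\circ\operatorname{ev}_{0}$ vanishes there if $g\neq e$. On $\mathscr{C}_{gA}$ it acts as $i[\Theta(c(g)),\,\cdot\,]$. So on any given element of $\mathscr{B}$ it acts as a finite linear combination of the derivations $\delta_{u,v}$, where $\delta_{u,v}$ equals $i[\Theta_{u},\,\cdot\,]$ on $\mathscr{C}_{v}$ and vanishes on the other copies. Now $\delta_{u,v}$ is the derivative at $s=0$ of the map that conjugates $\mathscr{C}_{v}$ by $e^{is\Theta_{u}}$ and fixes the other copies. This map is the identity if $u=v$. If $u\neq v$ it preserves the trace, because conjugating one free factor by a unitary from another preserves freeness. This proves the claim.

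For $f\in\mathscr{A}$, the function $s\mapsto\tau(\operatorname{ev}_{s}f)$ is analytic. Its derivatives at $0$ are $\tau(\operatorname{ev}_{0}\delta^{q}f)=0$ for $q\geq1$, so it is constant. Thus $\operatorname{ev}_{0}f\mapsto\operatorname{ev}_{s}f$ extends to a trace-preserving endomorphism $\sigma_{s}$ of $M$ that fixes $\Theta$. Uniqueness of trajectories gives $\sigma_{s}\sigma_{s'}=\sigma_{s+s'}$, so $\sigma_{s}\in\mathscr{G}$. Finally,
\[
\frac{d}{ds}\sigma_{s}(g)=i\sigma_{s}\big(\Theta(c(g))g\big),\qquad\frac{d}{ds}\big(e^{-is\Theta}\sigma_{s}(g)\big)=ie^{-is\Theta}\sigma_{s}\big(\Theta(c(g)-\delta_{A})g\big).
\]
Integrate over $[0,1]$ and take $\sigma=\sigma_{1}$.
\end{proof}

Think of $1/|A_{i}|$ as the weight of $x_{i}$. Each of $y_{1},y_{2},y_{3}$ may be lighter than $x_{j}$, but together they are heavier. This is what makes the following lemma true.

\begin{lem}\label{lem:cocycle}
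For $m\geq32$ there is an admissible cocycle with $\Vert c(y_{i})\Vert\leq10/\sqrt{m}$ for $i=1,2,3$ and $\Vert c(w_{j})-\delta_{A}\Vert\leq10/\sqrt{m}$.
\end{lem}

\begin{proof}
Let $E=\langle a_{k+1},a_{k+2}\rangle$. Then $A_{j+i}=A\times E_{i}$ with $E_{i}\subset E$. The orders of $E_{1},E_{2},E_{3}$ are $1,2,2$ or $2,2,4$, so $\sum_{i}|E_{i}|^{-1}\geq5/4$. Put $g_{p}=\big(\prod_{q<p}v_{q}y_{[q]}v_{q}^{-1}\big)v_{p}$. An admissible cocycle vanishes on each $v_{p}$, so
\[
c(w_{j})=\sum_{p=1}^{3m}g_{p}h_{[p]}.
\]

The stabilizer of the basis element $z$ in $\Lambda$ is $\langle a_{-1},\dots,a_{k}\rangle$. So the eight conjugates of $z$ and $z'$ by elements of $E$ are distinct members of the free basis, and $\langle E,z,z'\rangle=E*\mathbb{F}(z,z')$. Hence the $v_{p}$ are free from each other and from $E$. The endomorphism of $P$ that kills $y_{1},y_{2},y_{3}$ and fixes the other generators sends $g_{p}$ to $v_{p}$. It follows that
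\[
Q=\langle E,g_{1},\dots,g_{3m}\rangle=E*\mathbb{F}(g_{1},\dots,g_{3m}),\qquad Q\cap A=\{e\}.
\]
As $Q$ centralizes $A$, the map $q\mapsto qA$ identifies the real space $\ell^{2}(Q)$ with a space of $A$-invariant vectors in $\ell^{2}(P/A)$.

Let $e_{i}=|E_{i}|^{-1}\sum_{g\in E_{i}}g$, and define $T:\bigoplus_{i}e_{i}\ell^{2}(Q)\to\ell^{2}(Q)$ by $T(h)=\sum_{p}g_{p}h_{[p]}$. Let $\Pi_{p}$ be the projection onto the reduced words that begin with $g_{p}$. Then $T^{*}\xi=\xi'+\xi''$, where
\[
\xi_{i}'=e_{i}\sum_{[p]=i}g_{p}^{-1}\Pi_{p}\xi,\qquad\xi_{i}''=e_{i}\sum_{[p]=i}g_{p}^{-1}(1-\Pi_{p})\xi.
\]
By Cauchy--Schwarz, $\Vert\xi'\Vert^{2}\leq m\sum_{p}\Vert\Pi_{p}\xi\Vert^{2}\leq m\Vert\xi\Vert^{2}$. The vector $g_{p}^{-1}(1-\Pi_{p})\xi$ is supported on words that begin with $g_{p}^{-1}$. So these vectors and their translates by $E$ are mutually orthogonal, and
\[
\Vert\xi''\Vert^{2}=\sum_{i}|E_{i}|^{-1}\sum_{[p]=i}\Vert(1-\Pi_{p})\xi\Vert^{2}\geq\tfrac{5}{4}(m-1)\Vert\xi\Vert^{2}.
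\]
For $m\geq32$ this gives $\Vert T^{*}\xi\Vert\geq\frac{1}{10}\sqrt{m}\Vert\xi\Vert$. Hence $T(h)=\delta_{e}$ has a solution with $\Vert h\Vert\leq10/\sqrt{m}$. Restricting the $h_{i}$ to a sufficiently large finite $E$-invariant subset of $Q$ gives the required cocycle.
\end{proof}

\begin{lem}\label{lem:iso}
For $m\geq32$ there is a trace-preserving isomorphism $\alpha_{j}:L(G_{j+1})\to L(G_{j})$ which is the identity on $\Lambda$ and satisfies
\[
\Vert\alpha_{j}(\rho_{j}(x_{i}))-x_{i}\Vert_{2}\leq21/\sqrt{m}\qquad\text{for all }i\geq j.
\]
\end{lem}

\begin{proof}
Write $\rho^{(m)}$ for $\rho_{j}$ with parameter $m$. The element $x=x_{j}(w_{j}x_{j+5})^{-1}$ is the image of $x_{j}$ under an automorphism of $G_{j}$ fixing $P$, so Lemma \ref{lem:flow} applies to it. Note that $xw_{j}x_{j+5}=x_{j}$. With the cocycle of Lemma \ref{lem:cocycle}, we obtain $\sigma^{(m)}\in\mathscr{G}$ such that $\sigma^{(m)}\rho^{(m)}$ moves every letter of $G_{j}$ by at most $20/\sqrt{m}$.

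To obtain surjectivity we argue as in \cite{S2,S3}. Let $\mathscr{X}$ be the closure of $\{\sigma|_{L(P)}:\sigma\in\mathscr{G}\}$ for the metric $\sum_{i}\Vert\phi(y_{i})-\psi(y_{i})\Vert_{2}$. It is a complete metric space of trace-preserving embeddings $L(P)\to M$. For $f\in M$ and $\eta>0$, consider the open set of $\phi\in\mathscr{X}$ such that $f$ is at distance less than $\eta$ from $\phi(\mathbb{C}P)$.

This set is dense. Indeed, given $\sigma\in\mathscr{G}$, choose $f_{0}\in\mathbb{C}G_{j}$ with $\Vert\sigma(f_{0})-f\Vert_{2}<\eta$. As $m'\to\infty$, the restriction of $\sigma\sigma^{(m')}$ to $L(P)$ tends to that of $\sigma$, while $\sigma\sigma^{(m')}(\rho^{(m')}f_{0})\to\sigma(f_{0})$.

By Baire's theorem, the embeddings with $L^{2}$-dense range are dense in $\mathscr{X}$. Such an embedding is onto. Take for $\alpha_{j}$ one that is close enough to $\sigma^{(m)}|_{L(P)}$.
\end{proof}

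\subsection{A free group factor.}

\begin{thm}\label{thm:free}
The sequence $(m_{j})$ can be chosen so that $L(\Gamma)\cong L(\mathbb{F}_{2})$. Thus there is a finitely generated sofic group with $\bet=0$ whose von Neumann algebra is not strongly $1$-bounded.
\end{thm}

\begin{proof}
Put $\phi_{j}=\alpha_{1}\cdots\alpha_{j-1}\pi_{j}:\mathbb{C}G_{1}\to L(G_{1})$. This homomorphism depends only on the choices made before step $j$, and its range is $L^{2}$-dense. By Lemma \ref{lem:iso}, $\phi_{j+1}=\alpha_{1}\cdots\alpha_{j-1}(\alpha_{j}\rho_{j})\pi_{j}$ tends pointwise to $\phi_{j}$ as $m_{j}\to\infty$.

Enumerate $G_{1}$, and fix an $L^{2}$-dense sequence $(f_{i})$ in $L(G_{1})$. Given $\phi_{j}$, choose a finite set $\mathscr{F}_{j}\subset\mathbb{C}G_{1}$ that contains $\mathscr{F}_{j-1}$, the first $j$ elements of $G_{1}$, and elements whose images under $\phi_{j}$ are within $1/j$ of $f_{1},\dots,f_{j}$. Then choose $m_{j}$ so large that $\Vert\phi_{j+1}(f)-\phi_{j}(f)\Vert_{2}<2^{-j}$ for $f\in\mathscr{F}_{j}$.

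The $\phi_{j}$ converge pointwise to a $*$-homomorphism $\phi$ with $L^{2}$-dense range. For $g\in G_{1}$, the trace $\tau(\phi_{j}(g))$ is $1$ if $\pi_{j}(g)=e$ and $0$ otherwise. So $\tau(\phi(g))$ is $1$ if $g$ is trivial in $\Gamma$ and $0$ otherwise. Hence $\phi$ induces an isomorphism $L(\Gamma)\cong L(G_{1})$. Now apply Lemmas \ref{lem:betti} and \ref{lem:LG}.
\end{proof}

\subsection{Sharpness of the main estimate.}

We use two facts about random unitaries. First, there is an absolute constant $C_{0}$ such that a $\Vert\cdot\Vert_{2}$-ball of radius $\delta$ in $U(N)$ has Haar measure at most $(C_{0}\delta)^{N^{2}}$ \cite{Sz}. Second, let $B$ be a fixed finite-dimensional algebra. A Haar unitary in the commutant of $B$ in $M_{N}(\mathbb{C})$ is asymptotically free with amalgamation over $B$, in probability, from any bounded deterministic family with a limit distribution \cite[\S3]{BDJ}.

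\begin{thm}\label{thm:sharp}
Let $m_{j}=2^{6^{j}}$ and $\gamma=\log2/\log36\approx0.19$. Then $b(s)=O((\log s)^{-\gamma})$, and there are $c,C>0$ such that, for small $\epsilon$,
\[
c|\log\epsilon|^{1-\gamma}\leq\K_{\epsilon}(X)-|\log\epsilon|\leq C|\log\epsilon|^{1-\gamma}.
\]
In particular, $L(\Gamma)$ is not strongly $1$-bounded.
\end{thm}

\begin{proof}
We have $|w_{j}|=O(jm_{j}^{2})$, so $\log_{2}\lambda_{j}\leq\frac{2}{5}6^{j}+O(j^{2})$. Also $|A_{j}|$ is comparable to $2^{j/2}=(6^{j})^{\gamma}$. Lemma \ref{lem:betti} gives the bound on $b$, and Theorem \ref{thm:groups} then gives the upper estimate.

For the lower estimate, put $\epsilon_{j}=2^{-6^{j}/11}$ and choose $j$ with $\epsilon_{j}\leq\epsilon<\epsilon_{j-1}$. By Lemma \ref{lem:iso}, $\alpha_{i}\rho_{i}$ moves each element of $\pi_{i}(S)$ by at most
\[
21\lambda_{i}/\sqrt{m_{i}}\leq2^{-6^{i}/10+O(i^{2})}.
\]
So the maps $\alpha_{j}\cdots\alpha_{i-1}\pi_{i}$ converge on $S$ as $i\to\infty$. As in Theorem \ref{thm:free}, the limit defines a trace-preserving embedding $\phi:L(\Gamma)\to L(G_{j})$. For large $j$ it moves each of the seven generators by at most $\epsilon_{j}$, so $\Vert\phi(X)-\pi_{j}(X)\Vert_{2}<3\epsilon$.

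Fix $l$ and $\eta$. By Kaplansky's theorem, $\phi(X)$ can be approximated in $L^{2}$ by self-adjoint polynomials in $a_{0}$, $t$ and finitely many letters of $G_{j}$, whose values on all unitary tuples have norm at most $2$. Consequently every good enough unitary microstate $V$ for these generators yields an element of $\Omega_{2}(l,\eta,N)$ within $4\epsilon$ of $\pi_{j}(X)(V)$. We may assume that $x_{j}$ is among the letters used.

In $G_{j}$, the letter $x_{j}$ is a word of length at most $\lambda_{j-4}$ in $\pi_{j}(S)$. Put $\delta=11\lambda_{j-4}\epsilon$. Suppose that the $t$-entries of $V$ and $V'$ are at least $10\epsilon$ apart, or that their $x_{j}$-entries are at least $\delta$ apart. Then $\pi_{j}(X)(V)$ and $\pi_{j}(X)(V')$ are at least $10\epsilon$ apart. So the resulting microstates for $X$ cannot lie in the same open $\epsilon$-ball. For large $j$,
\[
\log_{2}(1/\delta)\geq\frac{6^{j}}{66}-\frac{2}{5}6^{j-4}-O(j^{2})\geq\frac{6^{j}}{70}.
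\]

Let $\Lambda$ act by the regular representation of $(\mathbb{Z}/2)\wr(\mathbb{Z}/p)$, of dimension $N=p2^{p}$, where $p\to\infty$. Represent each letter $x_{i}$ that is used by an independent Haar unitary in the commutant of $A_{i}$. By the second fact above, applied to one letter at a time, this is a good enough microstate with probability at least $1/2$.

The $x_{j}$-entry consists of $q=|A_{j}|$ independent Haar blocks of size $N/q$. If it is within $\delta$ of a given block unitary, then at least half of its blocks are within $2\delta$ of the corresponding blocks, in their own normalized norms. This has probability at most $2^{q}(2C_{0}\delta)^{N^{2}/(2q)}$. So there are at least $2^{-q-1}(2C_{0}\delta)^{-N^{2}/(2q)}$ microstates with the same $t$-entry and $\delta$-separated $x_{j}$-entries.

For large $p$, a Haar unitary in $U(N)$ is within $\epsilon$ of a conjugate of this $t$-entry with probability at least $1/2$, since both spectra equidistribute on the circle. So the $t$-entry has at least $\frac{1}{2}(11C_{0}\epsilon)^{-N^{2}}$ conjugates that are $10\epsilon$-separated. Conjugating the whole family of microstates accordingly, we obtain
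\[
\K_{\epsilon}(X)\geq\log\frac{1}{11C_{0}\epsilon}+\frac{1}{2|A_{j}|}\log\frac{1}{2C_{0}\delta}.
\]
The last term is at least a constant multiple of $6^{j}2^{-j/2}$, which is comparable to $|\log\epsilon|^{1-\gamma}$. In particular $X$ is not $1$-bounded.
\end{proof}

\begin{rem}
A bound $b(s)=O((\log s)^{-\kappa})$ implies strong $1$-boundedness if $\kappa>1$, by Theorem \ref{thm:groups}. It does not if $\kappa\leq\gamma$, by Theorem \ref{thm:sharp}. We do not know what happens for $\gamma<\kappa\leq1$.
\end{rem}

\begin{rem}
We have not settled the converse proposed in \cite[Conjecture 3.6]{S}, that $L(\Gamma)$ is not strongly $1$-bounded when $\Gamma$ is finitely presented and sofic with $\bet(\Gamma)>0$. It would make the vanishing of $\bet$ a $W^{*}$-invariant within that class. Theorem \ref{thm:free} shows that there is no such invariance among finitely generated sofic groups.
\end{rem}

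\begin{thebibliography}{99}

\bibitem{BDJ} N.~Brown, K.~Dykema and K.~Jung. Free entropy dimension in amalgamated free products. \emph{Proc. London Math. Soc.}, 97:339--367, 2008.

\bibitem{CSH} I.~Charlesworth, R.~de Santiago, B.~Hayes, D.~Jekel, S.~Kunnawalkam Elayavalli and B.~Nelson. Strong $1$-boundedness, $L^{2}$-Betti numbers, algebraic soficity, and graph products. arXiv:2305.19463.

\bibitem{Ch} E.~M.~Chirka. \emph{Complex analytic sets}. Kluwer, 1989.

\bibitem{DS} K.~Davidson and S.~Szarek. Local operator theory, random matrices and Banach spaces. In \emph{Handbook of the geometry of Banach spaces, I}, 317--366. North-Holland, 2001.

\bibitem{D} K.~Dykema. Interpolated free group factors. \emph{Pacific J. Math.}, 163:123--135, 1994.

\bibitem{ES} G.~Elek and E.~Szab\'o. On sofic groups. \emph{J. Group Theory}, 9:161--171, 2006.

\bibitem{H} B.~Hayes. $1$-bounded entropy and regularity problems in von Neumann algebras. \emph{IMRN}, 2018(1):57--137.

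\bibitem{HJK1} B.~Hayes, D.~Jekel and S.~Kunnawalkam Elayavalli. Vanishing first cohomology and strong $1$-boundedness for von Neumann algebras. arXiv:2110.12324.

\bibitem{HJK2} B.~Hayes, D.~Jekel and S.~Kunnawalkam Elayavalli. Property (T) and strong $1$-boundedness for von Neumann algebras. arXiv:2107.03278.

\bibitem{HK} B.~Hayes and S.~Kunnawalkam Elayavalli. Strongly $1$-bounded inner amenable groups. arXiv:2603.14359.

\bibitem{J1} K.~Jung. Strongly $1$-bounded von Neumann algebras. \emph{Geom. Funct. Anal.}, 17:1180--1200, 2007.

\bibitem{J2} K.~Jung. The rank theorem and $L^{2}$-invariants in free entropy: global upper bounds. arXiv:1602.04726.

\bibitem{Lo} M.~Lotz. On the volume of tubular neighborhoods of real algebraic varieties. arXiv:1210.3742.

\bibitem{Lu} W.~L\"uck. \emph{$L^{2}$-invariants: theory and applications to geometry and $K$-theory}. Springer, 2002.

\bibitem{O1} OpenAI. An isomorphism of the free group factors. Preprint, github.com/openai/math, 2026.

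\bibitem{O2} OpenAI. A counterexample to the group-ring determinant conjecture. Preprint, github.com/openai/math, 2026.

\bibitem{PS} S.~Popa and D.~Shlyakhtenko. Representing the interpolated free group factors as group factors. \emph{Groups Geom. Dyn.}, 14, 2020.

\bibitem{S} D.~Shlyakhtenko. Von Neumann algebras of sofic groups with $\beta_{1}^{(2)}=0$ are strongly $1$-bounded. arXiv:1604.08606.

\bibitem{S2} D.~Shlyakhtenko. On the II$_{1}$ factors of Fuchsian groups. arXiv:2609.11074.

\bibitem{S3} D.~Shlyakhtenko. On the isomorphism of semicircular algebras. arXiv:2610.19590.

\bibitem{Sz} S.~Szarek. Metric entropy of homogeneous spaces. \emph{Banach Center Publ.}, 43:395--410, 1998.

\bibitem{V3} D.-V.~Voiculescu. The analogues of entropy and of Fisher's information measure in free probability theory, III. \emph{Geom. Funct. Anal.}, 6:172--199, 1996.

\bibitem{Vc} D.-V.~Voiculescu. Cyclomorphy. \emph{IMRN}, 2002(6):299--332.

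\bibitem{YC} Y.~Yomdin and G.~Comte. \emph{Tame geometry with application in smooth analysis}. Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
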